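\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\e}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Almost Ricci-flat K\"ahler manifolds]{Almost Ricci-flat K\"ahler manifolds and eigensections of the canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact K\"ahler manifold whose Ricci curvature is small at the scale of its diameter is Calabi--Yau, provided that it is noncollapsed, or has nonzero Todd genus, or has complex dimension at most three. In the last two cases the pinching constant depends only on the dimension, and no bound on the volume or the sectional curvature is assumed. The given metric is then Gromov--Hausdorff close to a Ricci-flat one. The main tool is a gradient estimate which forces the lowest eigensection of a suitable power of the canonical bundle to have no zeros.
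\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we ask whether a compact K\"ahler manifold with very small Ricci curvature must carry a Ricci-flat metric. Recall that a closed manifold is called almost Ricci-flat if it has metrics with $\sup|\Ric|\cdot\diam^2$ arbitrarily small. For the sectional curvature the corresponding manifolds were classified by Gromov \cite{Gr}, and the K\"ahler ones admit flat metrics (see \cite{Zh}). Much less is known for the Ricci curvature; see for instance \cite{An,BK,KL,Lo,Su}. Anderson \cite{An} found collapsing almost Ricci-flat $4$-manifolds which have no Ricci-flat metric. Brendle and Kapouleas \cite{BK} found noncollapsed almost Ricci-flat metrics together with an obstruction to perturbing them to Ricci-flat ones. In the positive direction, Kapovitch and Lott \cite{KL} proved that a noncollapsed almost Ricci-flat $4$-manifold has a Ricci-flat metric if it is spin with nonzero $\hat A$-genus, or if its fundamental group is large enough. Their argument needs both the dimension restriction and the volume bound.

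For K\"ahler metrics, Yau's theorem \cite{Ya} reduces the question to the vanishing of the real first Chern class. This vanishing is clear when the manifold and the K\"ahler class are fixed and the Ricci curvature tends to zero. The problem is to find a pinching constant that depends on neither, and we are not aware of an earlier result of this kind. We solve the noncollapsed problem in every dimension. We also remove the volume bound in complex dimension at most three, and in every dimension when the Todd genus is nonzero.

Our starting point is an observation of Lu, Zhang and Zhu \cite{LZZ}. When the gradient of a section of the canonical bundle is differentiated twice, the only curvature terms that arise are the Ricci tensor and the derivative of the scalar curvature, and the latter disappears after an integration by parts. They used this to bound eigenvalues and heat kernels. We apply it to all powers of the canonical bundle, in order to show that an eigensection with a small eigenvalue has no zeros. The main work is then to find a power with a small eigenvalue.

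The main results are Theorem \ref{thmain} below and Theorems \ref{thodd} and \ref{thGH}. We first fix the notation. All manifolds are connected. The volume of $M$ is $|M|$, the symbol $\fint$ denotes the average over $M$, and $\|f\|_p=(\fint|f|^p)^{1/p}$. For $p\le\infty$ we put
\[
\mu_p(g)=\diam(M)^2\,\|\Ric\|_p,\qquad \mu(g)=\mu_\infty(g).
\]
These quantities are scale invariant. We write $K_M$ for the canonical bundle and $\chi(\OO_M)=\sum_j(-1)^jh^{0,j}(M)$ for the Todd genus.

\begin{theorem}\label{thmain}
For $m\ge2$, $v>0$ and $m<p\le\infty$ there are positive constants $\e_1(m,v)$, $\e_2(m,p)$ and $\e_3$ with the following property. Let $(M,g)$ be a compact K\"ahler manifold of complex dimension $m$ which satisfies one of these conditions:
\begin{itemize}
\item[(a)] $|M|\ge v\diam(M)^{2m}$ and $\mu(g)\le\e_1(m,v)$;
\item[(b)] $\chi(\OO_M)\ne0$ and $\mu_p(g)\le\e_2(m,p)$;
\item[(c)] $m\le3$ and $\mu(g)\le\e_3$.
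\end{itemize}
Then $c_1(M)=0$ in $H^2(M,\RR)$. Consequently the K\"ahler class of $g$ contains a Ricci-flat K\"ahler metric.
\end{theorem}

\begin{remark}
We do not settle the volume-free problem completely. The case left open is that of collapsing metrics on manifolds with $m\ge4$ and $\chi(\OO_M)=0$. Theorem \ref{thodd} shows that a counterexample would have, on a finite cover, twisted Dolbeault cohomology in an odd degree between $3$ and $m-1$ that does not come from the Albanese torus.
\end{remark}

\begin{remark}
By (c), a K\"ahler surface with $\mu(g)\le\e_3$ is a torus, a hyperelliptic surface, a K3 surface or an Enriques surface. By (b), every K\"ahler metric on a rationally connected manifold satisfies $\sup|\Ric|\ge\e(m)\diam(M)^{-2}$. For $m=1$ the conclusion of the theorem follows from the Gauss--Bonnet formula and volume comparison.
\end{remark}

\begin{remark}
Statement (b) is false for $p<m$. Blow up a point on a product of Ricci-flat K3 surfaces. Flatten the K\"ahler potential on a ball of radius $t$ and insert a fixed metric on the blown-up ball, scaled by $t$. The Ricci curvature is then $O(t^{-2})$ and is supported in a set of volume $O(t^{2m})$. Hence $\mu_p\to0$ as $t\to0$, although $\chi(\OO_M)\neq0$ and $c_1(M)\ne0$.
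\end{remark}

\begin{remark}\label{remnil}
On a collapsed manifold, a line bundle with small curvature need not have vanishing real Chern class. Let $Q_j$ be the circle bundle over $\RR^4/\mathbb Z^4$ with Euler class $j\,dx_1\wedge dx_2+(j+1)\,dx_3\wedge dx_4$, and give it the connection metric with fibres of length $j^{-2}$. Its diameter is bounded and its curvature tends to zero. The integral class $dx_1\wedge dx_2+dx_3\wedge dx_4$ pulls back to a nonzero real class on $Q_j$, which is represented by $-j^{-1}dx_3\wedge dx_4$. So integrality of $c_1(M)$ alone cannot explain (b) or (c).
\end{remark}

Several ingredients are adapted from earlier work. Besides \cite{LZZ}, oscillation estimates for eigensections appear in \cite{ACGR,BBC}, and Proposition \ref{trivial} is a result of that type. Bounding an index by counting almost parallel spinors goes back to Gromov and Gallot; see \cite{CGH} for recent applications to genera. Our comparison of twisted forms for many powers of one line bundle is modelled on a nonvanishing argument of Demailly, Peternell and Schneider \cite{DPS}. Twisting by a family of flat bundles is due to Lusztig \cite{Lu}.

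The paper is arranged as follows. Section 2 contains the Bochner formula and the gradient estimate, followed by the noncollapsed case. In Section 3 we replace the volume bound by an index argument and finish the proof of Theorem \ref{thmain}. In Section 4 we estimate the distance from $g$ to the Ricci-flat metric.

\section{Bochner formula and elliptic estimates on line bundles}

In this section $M$ is a closed Riemannian manifold of dimension $n=2m\ge4$, scaled so that $\diam(M)=1$. It need not be K\"ahler. We fix $m<p<\infty$ and set
\[
N=m+p\in(n,2p),\qquad \nu=\frac{N}{N-2},\qquad p'=\frac p{p-1}<\nu .
\]
Unless stated otherwise, $C$ denotes a constant depending only on $m$ and $p$.

By a theorem of Gallot \cite{Ga}, there are $\e_0,\gamma>0$, depending only on $n$ and $N$, such that $\|\Ric\|_{N/2}\le\e_0$ implies
\[
|\partial\Omega|/|M|\ge\gamma\,(|\Omega|/|M|)^{1-1/N}
\]
for all smooth domains with $|\Omega|\le|M|/2$. We assume from now on that $\|\Ric\|_p\le\e_0$, so that this inequality holds. Its standard consequences are the Sobolev--Poincar\'e and Morrey inequalities for Lipschitz functions:
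\begin{align}
\Big\|f-\fint f\Big\|_{2\nu}&\le C\|\nabla f\|_2,\label{sob}\\
\osc f&\le C(m,p,\beta)\|\nabla f\|_\beta\qquad(\beta>N).\label{morrey}
\end{align}

By a line bundle we mean a Hermitian line bundle $L$ with a unitary connection. In an orthonormal frame its curvature is given by
\[
\nabla_i\nabla_js-\nabla_j\nabla_is=F_{ij}s,
\]
and repeated indices are summed. We write $\Delta=\nabla_i\nabla_i=-\nabla^*\nabla$, and $\lambda_1(L)$ for the lowest eigenvalue of $\nabla^*\nabla$ on $L$. A line bundle is called trivial if it is topologically trivial.

The following is the formula of \cite[Lemma 2.1]{LZZ}, written for an arbitrary line bundle.

\begin{lemma}\label{boch}
Every smooth section $s$ of $L$ satisfies
\begin{equation}\label{eqboch}
\begin{aligned}
\tfrac12\Delta|\nabla s|^2={}&|\nabla^2s|^2+\re\langle\nabla\Delta s,\nabla s\rangle+R_{jk}\langle\nabla_ks,\nabla_js\rangle\\
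&+\re\langle F_{ij}\nabla_is+\nabla_i(F_{ij}s),\nabla_js\rangle .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Commuting derivatives twice gives
\[
\begin{aligned}
\nabla_i\nabla_i\nabla_js&=\nabla_i\nabla_j\nabla_is+\nabla_i(F_{ij}s)\\
&=\nabla_j\Delta s+R_{jk}\nabla_ks+F_{ij}\nabla_is+\nabla_i(F_{ij}s).
\end{aligned}
\]
Substitute this into $\frac12\Delta|\nabla s|^2=|\nabla^2s|^2+\re\langle\Delta\nabla s,\nabla s\rangle$.
\end{proof}

If $M$ is K\"ahler and $L=K_M^k$, then $F$ is $\sqrt{-1}\,k$ times the Ricci form, so that $|F|=|k||\Ric|$. In this case \eqref{eqboch} involves the Ricci tensor and its divergence only.

We proceed in four steps: a mean value inequality, a gradient estimate for eigensections, a criterion for triviality, and the construction of a test section in the noncollapsed case.

\begin{lemma}\label{mvi}
Let $u\ge0$ be a Lipschitz function with $\Delta u\ge-Vu$ weakly, where $V\ge0$ and $\|V\|_p\le1$. Then $\sup u\le C\|u\|_2$.
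\end{lemma}

\begin{proof}
For $t\ge1$, testing with $u^{2t-1}$ gives
\[
\fint|\nabla u^t|^2\le\frac{t^2}{2t-1}\fint Vu^{2t}\le t\|u^t\|_{2p'}^2 .
\]
By \eqref{sob}, $\|u\|_{2t\nu}\le(Ct)^{1/(2t)}\|u\|_{2tp'}$. Iterating with $t=(\nu/p')^j$, $j=0,1,\dots$, we obtain
\[
\sup u\le C\|u\|_{2p'}\le C\|u\|_2^{1/p'}(\sup u)^{1-1/p'} .\qedhere
\]
\end{proof}

By Kato's inequality, the lemma applies to $u=|\psi|$ whenever $\psi$ is a section of a Hermitian vector bundle with $|\Delta\psi|\le V|\psi|$.

\begin{lemma}\label{grad}
There are $\beta>N$ and $\kappa_0\in(0,\e_0]$, depending only on $m$ and $p$, with the following property. Suppose that $\|\Ric\|_p+\|F\|_p\le\kappa\le\kappa_0$, and that $\Delta s=-\lambda s$ with $\lambda\le1$ and $\|s\|_2=1$. Then
\[
\|\nabla s\|_\beta\le C(\sqrt\lambda+\kappa).
\]
\end{lemma}

\begin{proof}
Note that $p>2$ and $N>4$. At $t=(N-2)/2$ the inequality
\begin{equation}\label{choicet}
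(t-1)\frac p{p-2}<t\nu
\end{equation}
is equivalent to $2p>N$. So we can fix $t>(N-2)/2>1$ satisfying \eqref{choicet}. Then $\beta=2t\nu>N$.

By Lemma \ref{mvi}, $\sup|s|\le C$. Let $w=|\nabla s|^2+\tau$ with $\tau>0$. Lemma \ref{boch} gives
\begin{equation}\label{eqw}
\tfrac12\Delta w\ge|\nabla^2s|^2-(1+|\Ric|+|F|)w+\re\langle\nabla_i(F_{ij}s),\nabla_js\rangle .
\end{equation}
We multiply by $w^{t-1}$ and integrate. The left side gives a nonpositive contribution. In the last term we move the derivative off the curvature. Since $|\nabla w|\le2w^{1/2}|\nabla^2s|$, we have
\[
|\nabla(w^{t-1}\nabla s)|\le(2t-1)w^{t-1}|\nabla^2s|,
\]
and therefore
\[
\begin{aligned}
\Big|\fint w^{t-1}\langle\nabla_i(F_{ij}s),\nabla_js\rangle\Big|&\le C\fint|F|\,w^{t-1}|\nabla^2s|\\
&\le\frac12\fint w^{t-1}|\nabla^2s|^2+C\fint|F|^2w^{t-1}.
\end{aligned}
\]
As $|\nabla w^{t/2}|^2\le t^2w^{t-1}|\nabla^2s|^2$, it follows from \eqref{eqw} that
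\[
\fint|\nabla w^{t/2}|^2\le C\fint(1+|\Ric|+|F|)w^t+C\fint|F|^2w^{t-1}.
\]
Put $X=\|w\|_{t\nu}$. Apply \eqref{sob} to $w^{t/2}$, and then H\"older's inequality, using $p'<\nu$ and \eqref{choicet}. This yields
\[
X^t\le C\|w\|_t^t+C\kappa X^t+C\kappa^2X^{t-1}.
\]
For small $\kappa_0$ the middle term is absorbed. Also $\|w\|_t\le\|w\|_1^\theta X^{1-\theta}$ for some $\theta=\theta(m,p)\in(0,1)$. Hence
\[
X\le C(\|w\|_1+\kappa^2)=C(\lambda+\tau+\kappa^2),
\]
and we let $\tau\to0$.
\end{proof}

\begin{proposition}\label{trivial}
There is $\delta=\delta(m,p)>0$ such that $L$ is trivial whenever
\[
\|\Ric\|_p\le\delta,\qquad\|F\|_p\le\delta,\qquad\lambda_1(L)\le\delta .
\]
\end{proposition}

\begin{proof}
Let $s$ be an eigensection for $\lambda_1(L)$ with $\|s\|_2=1$, so that $\max|s|\ge1$. By \eqref{morrey} and Lemma \ref{grad}, $\osc|s|\le C(\sqrt\delta+\delta)$. This is less than $1$ for small $\delta$, and then $s$ has no zeros.
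\end{proof}

The bundle $L$ itself need not have a small eigenvalue, even when it is flat. Under a volume bound, however, some power of it does.

\begin{proposition}\label{noncol}
For every $v>0$ there are $\e(m,v)>0$ and $k_0(m,v)$ with the following property. If $|M|\ge v$, $|\Ric|\le\e$ and $|F|\le\e$, then $L^k$ is trivial for some $1\le k\le k_0$.
\end{proposition}

\begin{proof}
We take $p=n$, and in this proof $C$ may also depend on $v$. For $0<r\le1/4$, let $\mathcal G$ be the set of $x\in M$ for which there is an embedding $\Phi$ of the Euclidean ball of radius $r$ with
\[
\Phi(0)=x,\qquad \tfrac14g_{\mathrm{Eucl}}\le\Phi^*g\le4g_{\mathrm{Eucl}} .
\]
Cheeger and Naber \cite[Theorem 1.3 and the remark after it]{CN} proved that, under a two-sided Ricci bound and a lower volume bound, the points with harmonic radius at most $r$ have volume $O(r^a)$ for every $a<4$. In particular
\begin{equation}\label{badset}
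|M\setminus\mathcal G|\le Cr^3|M| .
\end{equation}

\emph{Step 1. Local sections.} Put $\rho=r/20$ and choose a maximal $\rho$-separated subset $x_1,\dots,x_J$ of $\mathcal G$. By volume comparison $J\le J_0(m,r)$, and the closed balls $B_a=\bar B(x_a,3\rho)$ overlap at most $C$ times. The chart at $x_a$ covers $B(x_a,10\rho)$. Parallel transport along its coordinate rays gives a unit section $e_a$ of $L$ there, with
\[
|\nabla e_a|\le4r\e\le\e .
\]
If $B_a$ meets $B_b$, then $B_b\subset B(x_a,10\rho)$. On $B_b$ we can then write $e_a=g_{ab}e_b$ with $|g_{ab}|=1$ and $|dg_{ab}|\le2\e$. Thus $|g_{ab}-z_{ab}|\le\e$ on $B_b$, where $z_{ab}=g_{ab}(x_b)$.

\emph{Step 2. Choice of the power.} By Dirichlet's box principle there is an integer $k$ with
\[
1\le k\le k_0:=\lceil2\pi r^{-2}\rceil^{J_0^2}
\]
such that $|z_{ab}^k-1|\le r^2$ for all these pairs. Assume that $\e\le r^2/k_0$. Then
\begin{equation}\label{close}
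|e_a^k-e_b^k|\le2r^2\ \text{ on }B_a\cap B_b,\qquad|\nabla e_a^k|\le r^2 .
\end{equation}

\emph{Step 3. Gluing.} Let
\[
\phi_a=\min\{1,(3-d(x_a,\cdot)/\rho)_+\},\qquad\eta_a=\frac{\phi_a}{\max\{1,\sum_b\phi_b\}},\qquad\eta=\sum_a\eta_a .
\]
Then $\supp\eta_a\subset B_a$ and $\sum_a|\nabla\eta_a|\le C/r$. Moreover $0\le\eta\le1$, and $\eta=1$ on a neighborhood of $\mathcal G$. Consider the Lipschitz section $s=\sum_a\eta_ae_a^k$ of $L^k$. On $B_b$ we have
\[
\nabla s=d\eta\otimes e_b^k+\sum_ad\eta_a\otimes(e_a^k-e_b^k)+\sum_a\eta_a\nabla e_a^k .
\]
By \eqref{close}, $|\nabla s|\le|\nabla\eta|+Cr$ almost everywhere, and $|s|\ge1-2r^2$ on $\mathcal G$. Together with \eqref{badset} this gives $\|\nabla s\|_2^2\le Cr$, and $\|s\|_2\ge1/2$ for small $r$. Hence $\lambda_1(L^k)\le Cr$. The curvature of $L^k$ is at most $k\e\le r^2$. We now fix $r=r(m,v)$ so small that Proposition \ref{trivial} applies to $L^k$.
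\end{proof}

\section{The case without a volume bound}

In this section $M$ is a compact K\"ahler manifold of complex dimension $m\ge2$. We keep the conventions of Section 2, including $\diam(M)=1$. By a \emph{higher Todd number} we mean an integral
\[
\int_M\Td(M)\wedge\beta_1\wedge\dots\wedge\beta_r,\qquad r\ge0,\quad\beta_j\in H^1(M,\RR).
\]
For $r=0$ this is $\chi(\OO_M)$. Our goal is the following result.

\begin{theorem}\label{thodd}
There is $\e(m)>0$ with the following property. Suppose that $\mu(g)\le\e(m)$ and that $c_1(M)\ne0$ in $H^2(M,\RR)$. Then all higher Todd numbers of $M$ vanish. Moreover, there are a finite unramified cover $M'$ with Albanese map $f:M'\to A$, a bundle $P\in\Pic^0(A)$, and an odd integer $j$ with $3\le j<m$, such that
\[
f^*:H^j(A,P)\longrightarrow H^j(M',f^*P)
\]
is not surjective.
\end{theorem}

We need three preliminary results. Let $E=\Lambda^{0,*}T^*M$, which has rank $2^m$. For a line bundle $L$, let
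\[
D_L=\sqrt2(\bar\partial_L+\bar\partial_L^*)
\]
be the Dirac operator on $E\otimes L$. Since $M$ is K\"ahler, the Lichnerowicz formula for the canonical spin$^c$ structure \cite[Appendix D]{LM} reads
\begin{equation}\label{lich}
D_L^2=\nabla^*\nabla+\mathcal W,\qquad|\mathcal W|\le C(|\Ric|+|F|).
\end{equation}
Once again the full curvature tensor is absent.

\begin{lemma}\label{parallel}
There is $\kappa_1(m,p)>0$ such that, if $\|\Ric\|_p+\|F\|_p\le\kappa\le\kappa_1$, then every $\psi\in\ker D_L$ with $\|\psi\|_2=1$ satisfies
\[
\sup|\psi|\le C,\qquad\|\nabla\psi\|_2^2\le C\kappa .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{lich} and Lemma \ref{mvi}. The second follows from the first and the identity $\fint|\nabla\psi|^2=-\fint\langle\mathcal W\psi,\psi\rangle$.
\end{proof}

The next lemma passes from the vector bundle $E$ to a line bundle, where Proposition \ref{trivial} is available.

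\begin{lemma}\label{pigeon}
There is $\kappa_2(m,p)>0$ with the following property. Let $L_0,\dots,L_r$, $r=2^m$, be line bundles with
\[
\|\Ric\|_p+\|F_{L_a}\|_p\le\kappa\le\kappa_2,\qquad\ker D_{L_a}\ne0 .
\]
Then $\lambda_1(L_a\otimes L_b^{-1})\le C\kappa$ for some $a>b$.
\end{lemma}

\begin{proof}
Choose $\psi_a\in\ker D_{L_a}$ with $\|\psi_a\|_2=1$. The Hermitian product of $E$ defines sections $h_{ab}=\langle\psi_a,\psi_b\rangle$ of $L_a\otimes L_b^{-1}$. By Lemma \ref{parallel},
\begin{equation}\label{hab}
\|\nabla h_{ab}\|_2^2\le C\kappa .
\end{equation}
The function $h_{aa}=|\psi_a|^2$ has average $1$, so \eqref{sob} gives $\|h_{aa}-1\|_2^2\le C\kappa$.

At any point, choose unit vectors in the lines $L_a$. Then $(h_{ab})$ becomes the Gram matrix of $r+1$ vectors in a space of dimension $r$. It is singular, so its Hilbert--Schmidt distance from the identity is at least $1$. That is,
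\[
\sum_a(h_{aa}-1)^2+2\sum_{a>b}|h_{ab}|^2\ge1\quad\text{on }M .
\]
We integrate this inequality. For small $\kappa_2$, some pair $a>b$ must satisfy
\[
\|h_{ab}\|_2^2\ge\frac1{2r(r+1)} .
\]
In view of \eqref{hab}, the Rayleigh quotient of $h_{ab}$ is at most $C\kappa$.
\end{proof}

\begin{proposition}\label{index}
There is $\e(m,p)>0$ with the following property. Suppose that some higher Todd number of $M$ is nonzero, and that $L$ is a line bundle with $\|\Ric\|_p+\|F\|_p\le\e$. Then $L^k$ is trivial for some $1\le k\le2^m+m$.
\end{proposition}

\begin{proof}
Let $\beta$ be a product of classes of degree one with $\int_M\Td(M)\wedge\beta\ne0$. Then
\[
Q(k)=\int_M\Td(M)\wedge e^{kc_1(L)}\wedge\beta
\]
is a polynomial of degree at most $m$ with $Q(0)\ne0$.

The torus $T=H^1(M,\RR)/H^1(M,\mathbb Z)$ parametrizes flat unitary connections $P$ on the trivial line bundle. Let $x_j$ be a basis of $H^1(M,\mathbb Z)$ and let $y_j$ be the dual basis of $H^1(T,\mathbb Z)$. By the index theorem for families \cite{AS,Lu}, the index bundle of the operators $D_{L^k\otimes P}$ has Chern character
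\[
\int_M\Td(M)\wedge e^{kc_1(L)}\wedge\exp\Big(\sum_jx_j\wedge y_j\Big)\in H^*(T,\RR).
\]
If $Q(k)\ne0$, this class is nonzero. So there is a flat connection $P_k$ with $\ker D_{L^k\otimes P_k}\ne0$.

At least $2^m+1$ of the integers $0,1,\dots,2^m+m$ are not roots of $Q$. We apply Lemma \ref{pigeon} to the corresponding bundles $L^k\otimes P_k$. It gives $0\le l<k\le2^m+m$ such that
\[
\lambda_1(L^{k-l}\otimes P_k\otimes P_l^{-1})\le C\e .
\]
This bundle has curvature $(k-l)F$, so for small $\e$ it is trivial by Proposition \ref{trivial}. Since $P_k$ and $P_l$ are trivial, so is $L^{k-l}$.
\end{proof}

We can now give the

\medskip
\noindent\emph{Proof of Theorem \ref{thodd}.}
We take $p=2m$. The first assertion is Proposition \ref{index} for $L=K_M$.

\emph{Step 1. Passing to a cover.} By the Margulis lemma of Kapovitch and Wilking \cite{KW}, a closed $n$-manifold with $\Ric\ge-(n-1)$ and diameter less than a dimensional constant has a nilpotent subgroup of index at most $d(n)$ in its fundamental group. After rescaling, this applies to $M$. The corresponding cover $M'$ has diameter at most $2d(n)\diam(M)$, so $\mu$ grows by a factor of at most $4d(n)^2$. Also $c_1(M')\ne0$.

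We replace $M$ by $M'$ and rescale to diameter one. Thus $\pi_1(M)$ is nilpotent, $\mu=\mu(g)$ is small, and all higher Todd numbers still vanish. In particular $\chi(M,P)=0$ for all $P\in\Pic^0(M)$. We give each such $P$ its flat unitary connection, and identify $\Pic^0(A)$ with $\Pic^0(M)$ by $f^*$. Put $q=\dim A=h^{0,1}(M)$. Recall that $H^*(A,P)=0$ for $P\ne\OO_A$.

\emph{Step 2. The map $f^*:H^*(A,P)\to H^*(M,P)$ is injective.} We only need to consider $P=\OO_A$. Let $\psi_1,\dots,\psi_r$ be $L^2$-orthonormal harmonic $(0,1)$-forms, where $r=\min\{q,m+1\}$. Lemma \ref{parallel} and \eqref{sob} give
\[
\sum_{a,b}\fint|\langle\psi_a,\psi_b\rangle-\delta_{ab}|^2\le C\mu<1 .
\]
So these forms are linearly independent at some point. This forces $r\le m$, and hence $r=q$. Their wedge products are therefore linearly independent. These products are conjugates of holomorphic forms, so they are harmonic. Since $H^*(A,\OO_A)=\Lambda^*H^1(M,\OO_M)$, the claim follows.

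\emph{Step 3. The map $f^*$ is onto in degrees $1$ and $m$.} Suppose that $H^m(M,P)\ne0$. A harmonic representative is a section of the line bundle $\Lambda^{0,m}\otimes P\cong K_M^{-1}\otimes P$. By Lemma \ref{parallel}, this bundle has $\lambda_1\le C\mu$. It is then trivial by Proposition \ref{trivial}, contrary to $c_1(M)\ne0$. Thus $H^m(M,P)=0$.

In degree $1$ the claim is clear for $P=\OO_M$. Otherwise $P$ has a nontrivial holonomy character $\sigma$. By Hodge theory, $H^1(M,P)$ is a direct summand of $H^1(\pi_1(M),\CC_\sigma)$, and we show that this group vanishes.

A cocycle $b$ defines an affine action $z\mapsto\sigma(\gamma)z+b(\gamma)$ of $\pi_1(M)$ on $\CC$. Choose $\gamma_0$ with $\sigma(\gamma_0)\ne1$. If the image contained the translation by some $w\ne0$, then iterated commutators with $\gamma_0$ would give the translations by $(\sigma(\gamma_0)-1)^iw\ne0$ for all $i$. This is impossible in a nilpotent group. Since all commutators act by translations, the image is abelian. It therefore fixes the unique fixed point of $\gamma_0$, which means that $b$ is a coboundary.

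\emph{Step 4. Conclusion.} Suppose that the second assertion of the theorem fails. By Steps 2 and 3, $f^*$ is then an isomorphism in every odd degree, for every $P$. If $q=0$, this gives $\chi(\OO_M)\ge1$, a contradiction. So $q\ge1$, and $\chi(A,P)=0=\chi(M,P)$. By Step 2, $f^*$ is an isomorphism in even degrees as well.

Let $\mathcal C$ be the cone of $\OO_A\to Rf_*\OO_M$. It is a bounded complex with coherent cohomology. By the projection formula, the hypercohomology of $\mathcal C\otimes P$ vanishes for every $P\in\Pic^0(A)$. By base change, the Fourier--Mukai transform of $\mathcal C$ is zero. This transform is an equivalence of the bounded coherent derived categories of a compact complex torus and its dual \cite{Mu,BBP}. Hence $\mathcal C=0$, that is, $Rf_*\OO_M=\OO_A$.

It follows that a general fibre $Z$ of $f$ has $\chi(\OO_Z)=1$. The class $[pt]$ of a point in $A$ is a product of classes of degree one, and $Z$ has trivial normal bundle. So
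\[
\int_M\Td(M)\wedge f^*[pt]=\int_Z\Td(Z)=1
\]
is a nonzero higher Todd number. This contradicts Step 1. \qed

\medskip
\noindent\emph{Completion of the proof of Theorem \ref{thmain}.}
Scale $g$ to have diameter one, and recall that the curvature of $K_M$ has norm $|\Ric|$. In case (a), a positive power of $K_M$ is trivial by Proposition \ref{noncol}. In case (b) the same holds by Proposition \ref{index}; if $p=\infty$, we use $\mu_{2m}\le\mu$. In case (c) there is no integer $j$ with $3\le j<m$, so Theorem \ref{thodd} rules out $c_1(M)\ne0$. The Ricci-flat metric is then provided by \cite{Ya}. \qed

\section{The Gromov--Hausdorff estimate}

Once the first Chern class is known to vanish, it is natural to compare $g$ with the Ricci-flat metric. This also requires no volume bound. Combined with Theorem \ref{thmain}, the next result shows that the almost Ricci-flat metrics considered there lie near Ricci-flat ones.

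\begin{theorem}\label{thGH}
There are positive constants $\e(m)$ and $C(m)$ with the following property. Let $(M,g)$ be a compact K\"ahler manifold of complex dimension $m\ge2$ with $c_1(M)=0$ and $\mu(g)\le\e(m)$. Let $g'$ be the Ricci-flat K\"ahler metric in the class of $g$. Then
\[
d_{GH}\big((M,g),(M,g')\big)\le C(m)\,\mu(g)^{1/(8m+2)}\diam(M,g).
\]
\end{theorem}

\begin{proof}
We may assume that $\diam(M,g)=1$ and $\mu=\mu(g)>0$. Take $p=n=2m$. Primes refer to $g'$, and averages are taken with respect to $g$.

\emph{Step 1. The metrics are close on average.} Write $dV'=e^hdV$. Since $g'$ is Ricci-flat, $h$ is a Ricci potential of $g$. So $a:=\sup|\Delta h|\le C\mu$. By \eqref{sob}, $\|h-\fint h\|_2\le Ca$. The function $u=|h-\fint h|+a$ satisfies $\Delta u\ge-u$, so Lemma \ref{mvi} gives $\osc h\le C\mu$. As $\fint e^h=1$, we conclude that $|h|\le C\mu$.

Let $a_1,\dots,a_m$ be the eigenvalues of $g'$ with respect to $g$. Then $\sum_j\log a_j=h$. Since the K\"ahler classes agree, $\fint\sum_ja_j=m$. The inequality $(\sqrt x-1)^2\le x-1-\log x$ therefore gives
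\begin{equation}\label{eig}
\fint\sum_j(\sqrt{a_j}-1)^2\le-\fint h\le C\mu .
\end{equation}
Exchanging the two metrics, we get the same bound with $a_j^{-1}$ in place of $a_j$.

\emph{Step 2. The distances are close on average.} The segment inequality \cite[Theorem 2.11]{CC} states that on a closed manifold with $\Ric\ge-(n-1)$ and diameter at most $D$, every continuous $\varphi\ge0$ satisfies
\[
\fint\fint\Big(\int_{\gamma_{xy}}\varphi\Big)\,dx\,dy\le C(n,D)\fint\varphi .
\]
Here $\gamma_{xy}$ is a minimal geodesic from $x$ to $y$. With $\varphi=\max_j(\sqrt{a_j}-1)_+$, we obtain from \eqref{eig} that
\[
\fint\fint(d'-d)_+\le C\sqrt\mu .
\]
So for some $x_0$, the complement of $B'(x_0,2)$ has volume at most $C\sqrt\mu\,|M|$. If there were a point $z$ with $d'(x_0,z)=4$, this complement would contain $B'(z,1)$. By volume comparison for $g'$,
\[
|B'(z,1)|'\ge6^{-n}|B'(x_0,2)|',
\]
which is impossible for small $\mu$. Hence $\diam(M,g')\le8$. We can now apply the segment inequality to $g'$ as well, and find that
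\begin{equation}\label{dist}
\fint\fint|d-d'|\le C_1\sqrt\mu .
\end{equation}

\emph{Step 3. Conclusion.} By volume comparison there is $c=c(m)>0$ such that every ball of radius $r\le1$, in either metric, has $g$-volume at least $cr^n|M|$. Define $r$ by $cr^{2n+1}=2C_1\sqrt\mu$, so that $r\le1$ for small $\mu$. Let
\[
S=\Big\{x\in M:\ \fint|d(x,z)-d'(x,z)|\,dz\le r^{n+1}\Big\}.
\]
By \eqref{dist}, $|M\setminus S|\le\frac12cr^n|M|$. Thus $S$ is $r$-dense for both metrics.

For $x,y\in S$, we average the inequality $d'(x,y)\le d'(x,z)+d'(y,z)$ over $z\in B(y,r)$. This gives
\[
d'(x,y)\le d(x,y)+2r+2r/c .
\]
Averaging over $B'(y,r)$ gives the same inequality with $d$ and $d'$ exchanged. Hence the Gromov--Hausdorff distance is at most $Cr$. Since $4n+2=8m+2$, this is the desired bound.
\end{proof}

\end{document}
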